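\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\res}{{\restriction}}
\DeclareMathOperator{\Stab}{Stab}

\title{Learning the orbits of non-free actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study orbit equivalence relations by means of learning in the limit. A learner reads a point and keeps proposing a representative for its orbit; it succeeds if equivalent points eventually receive the same proposals. We show that a successful learner exists exactly when the orbit relation embeds continuously into $E_0$, and we build learners for actions with arbitrary stabilizers. It follows that every Borel action of the lamplighter group is hyperfinite, a case of Weiss's question left open by Conley, Jackson, Marks, Seward, and Tucker-Drob. The same holds for all wreath products of a locally finite group by a virtually polycyclic group, and for Houghton's groups. For continuous actions of these groups on zero-dimensional spaces, the embedding into $E_0$ is continuous. We also remove the freeness assumption from the continuous embedding theorems of Gao--Jackson and Schneider--Seward.
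\end{abstract}

\maketitle

\section{Introduction}

This paper applies an idea from algorithmic learning theory to a problem about group actions: how to classify orbits when points may have nontrivial stabilizers.

\smallskip

In Gold's paradigm~\cite{Gol67}, a learner receives data by stages and may revise its conjectures, as long as they are right in the limit. Bazhenov, Cipriani, and San Mauro~\cite{BCSM23} proved that a countable family of structures is learnable in this sense if and only if its isomorphism relation reduces continuously to $E_0$, the relation of eventual agreement on $2^\omega$. They used this to measure learning problems by Borel equivalence relations; see \cite{RSS25} for a related notion of learning on Polish spaces. We use their correspondence in the other direction, and obtain reductions to $E_0$ by designing learners.

A countable Borel equivalence relation reduces to $E_0$ in a Borel way exactly when it is \emph{hyperfinite}, that is, an increasing union of Borel equivalence relations with finite classes~\cite{DJK94}. Weiss~\cite{Wei84} asked whether every Borel action of a countable amenable group has a hyperfinite orbit relation. The answer is positive for groups of polynomial growth~\cite{JKL02}, abelian groups~\cite{GJ15}, locally nilpotent groups~\cite{SS24}, and polycyclic groups and groups of local polynomial growth~\cite{CJM23}. Greb\'ik, Marks, Rozho\v{n}, and Shinko~\cite{GMRS26} recently added the groups of very slow intermediate growth, should any exist.

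\smallskip

Stabilizers have been a recurring obstacle in this program. Two instances concern us.

\begin{enumerate}
\item Conley, Jackson, Marks, Seward, and Tucker-Drob~\cite{CJM23} proved that \emph{free} Borel actions of the lamplighter group $\Z_2\wr\Z$ are hyperfinite, and left open whether all its Borel actions are. The problem is recalled in \cite[Section~1]{GMRS26}.
\item For a continuous action on a zero-dimensional space, one can ask for a \emph{continuous} embedding into $E_0$ (see \cite{KJ25} for this form of Weiss's question). Such embeddings exist for the shift actions of $\Z$ and $\Z^n$~\cite{BJ07,GJ15}, and for \emph{free} actions of abelian~\cite{GJ15} and locally nilpotent groups~\cite[Theorem~1.2]{SS24}. For non-free actions of these groups, those papers give only Borel embeddings. To our knowledge, the continuous problem has been open even for the shift action of $\bigoplus_\omega\Z$.
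\end{enumerate}

We solve both problems. First, \emph{every Borel action of $\Delta\wr Q$ is hyperfinite, whenever $\Delta$ is countable and locally finite and $Q$ is virtually polycyclic} (Corollary~\ref{cor:examples}). This is a special case of Theorem~\ref{thm:lamp}, which also covers Houghton's groups; for the latter we know of no earlier proof even for free actions. Second, \emph{for all these groups, and for all groups of local polynomial growth, every continuous action on a zero-dimensional separable metrizable space embeds continuously into $E_0$} (Theorems~\ref{thm:lamp} and~\ref{thm:poly}).

Learning is a natural language for these results. No finite amount of data about $x$ need confirm that $\gamma x=x$, but a learner can believe this equation until it is refuted. So the stabilizer is known in the limit, and the task is to keep the resulting mind changes from doing infinitely much harm.

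In Section~3 we prove the analogue, for orbit relations, of the characterization in \cite{BCSM23}. In Section~4 we show that learners for countably many $G_\delta$ sets can be merged into one. Section~5 treats the lamplighter group and its relatives, and Section~6 treats groups of local polynomial growth. The last section lists some problems that remain.

\section{Preliminaries}

Throughout, $\Gamma$ is a countable group with a fixed enumeration $\gamma_0=1,\gamma_1,\dots$. An \emph{embedding} of equivalence relations is an injective reduction.

\subsection*{Actions}
A \emph{$\Gamma$-space} is a closed set $X\subseteq 2^\omega$ on which $\Gamma$ acts by homeomorphisms. We write $E$ for the orbit relation, and we order $X$ lexicographically. It is enough to consider such actions.

\begin{lemma}[folklore]\label{lem:universal}
Suppose that the orbit relation of every $\Gamma$-space embeds continuously into $E_0$. Then the same holds for every continuous action of $\Gamma$ on a zero-dimensional separable metrizable space, and every Borel action of $\Gamma$ on a standard Borel space is hyperfinite.
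\end{lemma}

\begin{proof}
Regard $(2^\omega)^\Gamma$ as a $\Gamma$-space, with $(\delta z)(\gamma)=z(\gamma\delta)$. Given an action on $Y$, take an injection $e\colon Y\to2^\omega$, continuous in the first case and Borel in the second. The map $y\mapsto(e(\gamma y))_{\gamma\in\Gamma}$ is an equivariant injection of the same kind.
\end{proof}

\subsection*{Guessable sets and tame relations}
Let $X$ be a $\Gamma$-space and $Z\subseteq X$. A set $U\subseteq Z$ is \emph{guessable} in $Z$ if there are clopen sets $U_k\subseteq X$ whose characteristic functions converge on $Z$ to that of $U$. The guessable sets form a Boolean algebra containing the relatively closed sets.

Call $Z$ \emph{regular} if $\{z\in Z:\gamma z\in Z\}$ is closed in $Z$ for all $\gamma$. Invariant sets are regular. If $Z$ is regular and $U$ is guessable in $Z$, then so is $\{z\in Z:\gamma z\in U\}$.

An equivalence relation $R$ on a regular set $Z$ is \emph{bounded by} a finite set $B\subseteq\Gamma$ if $[z]_R\subseteq Bz$ for all $z\in Z$. It is \emph{tame} if it is bounded by some finite set and $\{z\in Z:z\mathrel{R}\gamma z\}$ is guessable for all $\gamma$. A bounded equivalence relation is tame whenever it is defined from tame relations and guessable sets by Boolean operations and quantifiers over sets $Bz$ with $B$ finite. We use this observation without further comment.

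\subsection*{Groups}
We say that $\Gamma$ has \emph{local polynomial growth} if all its finitely generated subgroups have polynomial growth. Abelian and locally nilpotent groups are examples. By the theorems of Gromov~\cite{Gro81} and Bass~\cite{Bas72}, for each finite symmetric set $F\ni1$ in such a group there are constants $c,e$ with
\begin{equation}\label{eq:growth}
c^{-1}r^e\leq|F^r|\leq c\,r^e\qquad\text{for all }r\geq1.
\end{equation}

Subgroups of virtually polycyclic groups are finitely generated, and their subquotients are virtually polycyclic. We need one result on the free actions of these groups. It says that they have finite dynamic asymptotic dimension, in the sense of \cite{GWY17}.

\begin{thm}[{\cite[Theorem~1.3 and Lemma~2.1]{CJM23}}]\label{thm:dad}
Let a virtually polycyclic group $\Lambda$ act freely and continuously on a compact zero-dimensional metrizable space $\Omega$. There is $d\in\omega$ with the following property. For every finite $F\subseteq\Lambda$, there are a clopen partition $V_0,\dots,V_d$ of $\Omega$ and a finite set $T\subseteq\Lambda$ such that, if $v_1,\dots,v_m\in F$ and the points $w,v_1w,\dots,v_m\cdots v_1w$ all lie in the same $V_i$, then $v_m\cdots v_1\in T$.
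\end{thm}

\subsection{The framework}
There are usually uncountably many orbits, so a learner cannot name them by finite symbols. It points to a member of the orbit instead.

\begin{defn}
Let $X$ be a $\Gamma$-space.
\begin{itemize}
\item A \emph{learner} is a sequence $\M=(\M_k)_{k\in\omega}$ of continuous maps from $X$ to the discrete set $\Gamma$.
\item Its $k$th \emph{conjecture} on input $x$ is the point $x_k:=\M_k(x)x$.
\item $\M$ \emph{learns} a set $Y\subseteq X$ if, for all $x,y\in Y$ with $x\mathrel{E}y$, we have $x_k=y_k$ for all but finitely many $k$.
\end{itemize}
A set $Y\subseteq X$ is \emph{learnable} if some learner learns it.
\end{defn}

Each $\M_k$ has finite range, by compactness. The conjectures on a given input need not converge.

\section{Learners and continuous embeddings}

Fix a $\Gamma$-space $X$. We first show that, when building a learner, one may freely use information that is available only in the limit.

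\begin{prop}\label{prop:limit}
Let $Y\subseteq X$.
\begin{enumerate}
\item If $Y$ is learnable, then $E\res Y$ is contained in the union of an increasing sequence of tame relations on $X$.
\item If $E\res Y$ is contained in the union of an increasing sequence of tame relations on a regular set $Z\supseteq Y$, then $Y$ is learnable.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $x\mathrel{R_n}y$ if $x_k=y_k$ for all $k\geq n$. This relation is closed, and it is bounded by $\M_n(X)^{-1}\M_n(X)$.

(2) Let $(R_n)$ be the sequence, with $R_n$ bounded by $B_n$. For $z\in Z$, let $s_n(z)$ be the least point of $[z]_{R_n}$, and let $h_n(z)$ be the first $\gamma\in B_n$ with $\gamma z=s_n(z)$. The fibers of $h_n$ are guessable. So there are continuous maps $h_{n,k}\colon X\to B_n$ that converge to $h_n$ on $Z$ as $k\to\infty$.

Given $k$ and $x\in X$, put $x^0:=x$ and $x^{n+1}:=h_{n,k}(x^n)x^n$ for $n<k$. Define
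\[
\M_k(x):=h_{k-1,k}(x^{k-1})\cdots h_{0,k}(x^0).
\]
If $x\in Z$, an induction on $n$ shows that $x^{n+1}=s_n(x)$ for all large $k$. Hence, if $x\mathrel{R_n}y$, then for all large $k$ we have $x^{n+1}=y^{n+1}$, and therefore $x^k=y^k$.
\end{proof}

The next theorem is modeled on \cite[Theorem~3.1]{BCSM23}. For free actions, the forward direction is essentially a lemma of Gao and Jackson (see \cite[Section~3]{SS24}), which records the unique group element joining two consecutive conjectures. Without freeness this element has to be learned too, and we record the mind changes about it.

\begin{thm}\label{thm:char}
An invariant set $Y\subseteq X$ is learnable if and only if $E\res Y$ embeds continuously into $E_0$.
\end{thm}

\begin{proof}
$(\Rightarrow)$: Let $\M$ learn $Y$. We may assume that $\M_0\equiv1$, so that $x_0=x$. Fix finite sets $D_j\subseteq\Gamma$ with $x_j\in D_jx_{j+1}$ for all $x$.

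\subsection*{Construction}
For $j\leq k$, let $\lambda_{j,k}(x)$ be the first $\delta\in D_j$ such that $\delta x_{j+1}$ and $x_j$ agree on their first $k$ bits. For large $k$, this is the first $\delta\in D_j$ with $\delta x_{j+1}=x_j$, which we call $\lambda_j(x)$. By uniform continuity, choose $p_k$ such that
\[
z\res p_k=z'\res p_k\ \Rightarrow\ (\delta z)\res k=(\delta z')\res k
\]
for all $j\leq k$ and $\delta\in D_j\cdots D_{k-1}$ (the empty product being $\{1\}$).

The $k$th \emph{report} on $x$ consists of the string $x_k\res p_k$, together with all pairs $(j,\lambda_{j,k}(x))$ such that either $j=k$, or $j<k$ and $\lambda_{j,k}(x)\neq\lambda_{j,k-1}(x)$. It depends continuously on $x$ and has finitely many possible values. Code these values by distinct binary strings of a common length, and let $f(x)$ be the concatenation of the codes. Then $f$ is continuous, and $f(x)\mathrel{E_0}f(y)$ if and only if almost all reports on $x$ and $y$ agree.

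\subsection*{Verification}
Let $x,y\in Y$ be $E$-equivalent, and suppose that $x_j=y_j$ for all $j\geq j_0$. The pairs with first coordinate $j\geq j_0$ are the same for $x$ and $y$. Pairs with first coordinate $j<j_0$ occur in only finitely many reports. So $f(x)\mathrel{E_0}f(y)$.

Now suppose that the reports on $x$ and $y$ agree from the $j_0$th on. For $j\geq j_0$, these reports determine $\lambda_{j,k}$ for all $k\geq j$, so $\lambda_j(x)=\lambda_j(y)$. Thus, for each $k\geq j_0$, the element $\lambda_{j_0}(x)\cdots\lambda_{k-1}(x)$ sends $x_k$ to $x_{j_0}$ and $y_k$ to $y_{j_0}$. By the choice of $p_k$, we get $x_{j_0}\res k=y_{j_0}\res k$. Hence $x_{j_0}=y_{j_0}$, and $x\mathrel{E}y$. The case $j_0=0$ shows that $f$ is injective.

\medskip

$(\Leftarrow)$: Let $f$ be a continuous embedding. Let $R_n$ be the equivalence relation on $Y$ generated by the pairs $(y,\gamma_iy)$ such that $i\leq n$ and $f(y)$, $f(\gamma_iy)$ agree from the $n$th bit on. Its classes have at most $2^n$ points, so related points are joined by chains of fewer than $2^n$ generating pairs. Thus $R_n$ is tame. These relations increase to $E\res Y$, and Proposition~\ref{prop:limit} applies.
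\end{proof}

In practice, our tame relations will not be increasing. The following standard device takes care of this.

\begin{lemma}\label{lem:nest}
Let $Z$ be regular, and let $1\in B_0\subseteq B_1\subseteq\cdots$ be finite sets with union $\Gamma$. For $n\geq1$, let $P_n$ be a tame relation on $Z$ bounded by $B_n$. Then the set of those $z\in Z$ such that
\[
B_{n-1}B_{n-1}z\cap Z\subseteq[z]_{P_n}\quad\text{for infinitely many }n
\]
is learnable.
\end{lemma}

\begin{proof}
Let $R_0$ be equality. Obtain $R_n$ by merging two $R_{n-1}$-classes whenever they are contained in the same $P_n$-class. By induction, $R_n$ is tame and bounded by $B_n$. If the displayed inclusion holds for $z$ and $n$, then $B_{n-1}z\cap Z\subseteq[z]_{R_n}$. Now apply Proposition~\ref{prop:limit}.
\end{proof}

\section{Learning piece by piece}

In the Borel setting one may split the space into countably many Borel pieces and treat them separately. A learner cannot tell which piece its input belongs to, not even in the limit. Nevertheless, we show that $G_\delta$ pieces are harmless. We begin with closed pieces.

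\begin{lemma}\label{lem:closed}
If $Y\subseteq X$ is learnable and $C_0,C_1,\dots$ are closed learnable sets, then $Y\cup\bigcup_jC_j$ is learnable.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:limit}, fix increasing sequences $(S^j_n)_n$ and $(R^\infty_n)_n$ of tame relations on $X$ whose unions contain $E\res C_j$ and $E\res Y$, respectively. For $x\in\Gamma C_j$, let $i_j(x)$ be the least $i$ with $\gamma_ix\in C_j$, and put $p_j(x):=\gamma_{i_j(x)}x$. For other $x$, put $i_j(x):=\infty$. Define
\[
x\mathrel{R^j_n}y\ \Leftrightarrow\ x=y,\ \text{ or }\ i_j(x),i_j(y)\leq n\text{ and }p_j(x)\mathrel{S^j_n}p_j(y).
\]
Since $C_j$ is closed, these relations are tame. They increase with $n$, and their union contains $E\res\Gamma C_j$.

\subsection*{Construction}
Let $R_0$ be equality, and suppose that $R_n$ is defined. The \emph{label} of an $R_n$-class is the least $j\leq n$ such that $i_j(x)\leq n$ for some $x$ in the class, or $\infty$ if there is no such $j$. Obtain $R_{n+1}$ by merging two $R_n$-classes whenever they have the same label $j$ and are contained in the same $R^j_n$-class. Each $R_n$ is tame.

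\subsection*{Verification}
On an orbit that meets no $C_j$, all labels are $\infty$, and by induction $R_{n+1}$ coincides with $R^\infty_n$. So the points of $Y$ in this orbit are eventually related.

Consider any other orbit, and let $j$ be least such that it meets $C_j$. Let $x$ be in the orbit. For all large $n$, the class $[x]_{R_n}$ has label $j$. From then on, this finite class does not grow until it is contained in an $R^j_n$-class. That eventually happens, because $\bigcup_nR^j_n$ relates all points of the orbit. Afterwards, $[x]_{R_n}\subseteq[x]_{R^j_n}$ remains true. Hence, if $y$ is in the same orbit and $n$ is large, $[x]_{R_n}$ and $[y]_{R_n}$ both have label $j$ and lie in one $R^j_n$-class. So $x\mathrel{R_{n+1}}y$, and Proposition~\ref{prop:limit} applies.
\end{proof}

In the terminology of \cite{KLW87}, the lemma shows that the closed learnable sets form a calibrated $\sigma$-ideal. A familiar compactness argument for such ideals gives the following.

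\begin{thm}\label{thm:sum}
If $X$ is the union of countably many learnable $G_\delta$ sets, then $X$ is learnable.
\end{thm}

\begin{proof}
Let $X=\bigcup_iY_i$, with each $Y_i$ learnable and $G_\delta$. Towards a contradiction, assume that $X_0:=X$ is not learnable. Given a closed nonlearnable set $X_i$, write $X_i\smallsetminus Y_i$ as a countable union of closed sets. By Lemma~\ref{lem:closed}, one of them is not learnable; call it $X_{i+1}$. The sets $X_i$ are nonempty, compact, and decreasing. A point of their intersection lies in no $Y_i$, which is impossible.
\end{proof}

\section{Lamplighter groups and their relatives}

Let $\log^*N$ be the number of times that one must apply $\log_2$ to $N$ to reach a value at most $1$.

\begin{defn}
A locally finite normal subgroup $A$ of $\Gamma$ is \emph{slow} if, for every finite $K\subseteq A$ and every $g\in\Gamma$, the finite groups
\[
K_k:=\langle g^jKg^{-j}:0\leq j\leq k\rangle
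\]
satisfy $\log^*|K_k|=o(k)$.
\end{defn}

\begin{thm}\label{thm:lamp}
Suppose that $\Gamma$ has a slow normal subgroup $A$ such that $\Gamma/A$ is virtually polycyclic. Then every $\Gamma$-space is learnable. Consequently, every continuous action of $\Gamma$ on a zero-dimensional separable metrizable space embeds continuously into $E_0$, and every Borel action of $\Gamma$ is hyperfinite.
\end{thm}

\begin{cor}\label{cor:examples}
The conclusions of Theorem~\ref{thm:lamp} hold for the following countable groups:
\begin{itemize}
\item[(a)] virtually polycyclic groups and, more generally, groups with a torsion abelian normal subgroup and a virtually polycyclic quotient by it;
\item[(b)] restricted wreath products $\Delta\wr Q$, with $\Delta$ locally finite and $Q$ virtually polycyclic, and in particular $\Z_2\wr\Z$;
\item[(c)] permutation groups that are virtually polycyclic modulo their finitely supported elements, such as Houghton's groups and $\mathrm{FSym}(\Z^d)\rtimes\Z^d$.
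\end{itemize}
\end{cor}

\begin{proof}
We check that the evident normal subgroups are slow. In (a), $|K_k|\leq|K_0|^{k+1}$. In (b), choose a finite subgroup $\Delta_0\leq\Delta$ containing all lamp values that occur in $K$ or in $g$. If $K$ is supported on $w$ positions, then $|K_k|\leq|\Delta_0|^{w(k+1)}$. In (c), if $K$ moves $w$ points, then $|K_k|\leq(w(k+1))!$.
\end{proof}

For the rest of the section, fix $\Gamma$ and $A$ as in Theorem~\ref{thm:lamp} and a $\Gamma$-space $X$. The idea is to break symmetry in the directions of $\Gamma/A$ by colorings that are invariant under any prescribed finite part of $A$. Such colorings do not depend on how the stabilizers meet $A$. To get them, we combine greedy coloring~\cite{KST99} with the color reduction of Cole and Vishkin~\cite{CV86}; see \cite{Ber23} for the use of such algorithms in descriptive set theory.

\begin{lemma}\label{lem:color}
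Let $g\in\Gamma$, and let $Z\subseteq X$ be invariant under $\langle A,g\rangle$, with $gz\notin Az$ for all $z\in Z$. For every finite $K\subseteq A$, there is a continuous map $c\colon Z\to\{0,\dots,5\}$ such that
\[
c(gz)\neq c(z)\quad\text{and}\quad c(az)=c(z)\qquad\text{for all }z\in Z,\ a\in K.
\]
\end{lemma}

\begin{proof}
Call a coloring $c$ \emph{proper} if $c(gz)\neq c(z)$ for all $z$. Fix a large $k$. For $z\in Z$, the finite sets $K_kz$ and $gK_kz$ are disjoint. If a clopen set $V$ contains the first and misses the second, then
\[
U:=\bigcap_{a\in K_k}a(V\smallsetminus g^{-1}V)
\]
is a $K_k$-invariant clopen neighborhood of $z$ with $gU\cap U=\emptyset$. Hence $Z$ has a partition into $K_k$-invariant, relatively clopen sets $U_0,U_1,\dots$ with $gU_m\cap U_m=\emptyset$.

By recursion on $m$, give each $z\in U_m$ the least color not taken by a point of $gK_kz\cup g^{-1}K_kz$ that lies in an earlier piece. This coloring is continuous, proper, and $K_k$-invariant, and it uses at most $2|K_k|+1$ colors.

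Suppose that $j\geq1$ and that $c$ is a continuous, proper, $K_j$-invariant coloring with $N$ colors, written in binary. Let $i(z)$ be the first position at which $c(z)$ and $c(gz)$ differ, and let $c'(z)$ consist of $i(z)$ and the digit of $c(z)$ at that position. Then $c'$ is continuous and proper, and it uses at most $2\lceil\log_2N\rceil$ colors. It is $K_{j-1}$-invariant, because $K_{j-1}$ and $gK_{j-1}g^{-1}$ are contained in $K_j$.

After $\log^*|K_k|+O(1)$ repetitions, at most six colors are left. Since $A$ is slow, we can choose $k$ larger than the number of repetitions. The final coloring is then $K_0$-invariant.
\end{proof}

Next we split the space according to the stabilizers, as is done in \cite[Section~8]{SS24} in the Borel setting. There may be uncountably many stabilizers, so we only record them modulo $A$. For a finitely generated subgroup $H\leq\Gamma$, put
\[
Y_H:=\{x\in X:H\leq\Stab(x)\leq AH\}.
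\]
These countably many sets are $G_\delta$. They cover $X$, because the image of each stabilizer in $\Gamma/A$ is finitely generated.

Fix $H$, and write $Y:=Y_H$. Let $N$ be the normalizer of $AH$ in $\Gamma$. The group $\Lambda:=N/AH$ is virtually polycyclic. We write $\bar\gamma$ for the image of $\gamma\in N$ in $\Lambda$, and record two facts.

\begin{itemize}
\item[(F1)] If $y,\gamma y\in Y$, then $\gamma\in N$. Indeed, $A\Stab(y)=AH=A\Stab(\gamma y)$, and $\gamma$ conjugates the first group to the last. For $\gamma\in N$ and $y\in Y$, we have $\gamma y\in Y$ if and only if $H$ fixes $\gamma y$. So $Y$ is regular.
\item[(F2)] If $\alpha,\beta\in N$ and $\bar\alpha=\bar\beta$, then there is $a\in A$ with $\alpha y=a\beta y$ for all $y\in Y$. Indeed, write $\beta^{-1}\alpha=a'h$ with $a'\in A$ and $h\in H$, and take $a:=\beta a'\beta^{-1}$.
\end{itemize}

\begin{lemma}\label{lem:cover}
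There is $d\in\omega$ with the following property. For every finite $F\subseteq N$ containing $1$, there are a partition of $Y$ into relatively clopen sets $U_0,\dots,U_d$ and a finite set $S\subseteq\Gamma$ such that, if $y_0,\dots,y_m$ lie in the same $U_i$ and $y_{j+1}\in Fy_j$ for all $j<m$, then $y_m\in Sy_0$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the compact space of all maps $w\colon(\Lambda\smallsetminus\{1\})\times\Lambda\to\{0,\dots,5\}$ such that
\begin{equation}\label{eq:proper}
w(q,qu)\neq w(q,u)\qquad\text{for all }q,u.
\end{equation}
Let $\Lambda$ act by $(vw)(q,u):=w(q,uv)$. The action is free, since $(vw)(v,1)=w(v,v)\neq w(v,1)$ for $v\neq1$. Each coordinate is constrained by at most two others. So a partial map that satisfies \eqref{eq:proper} within its domain extends to an element of $\Omega$.

Let $d$ be given by Theorem~\ref{thm:dad} for $\Omega$. Given $F$, apply that theorem to $\bar F$ to obtain $V_0,\dots,V_d$ and $T$, with $1\in T$. Membership in the sets $V_i$ depends only on a finite set $J$ of coordinates.

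\subsection*{Construction}
Fix a section $\sigma\colon\Lambda\to N$ with $\sigma(1)=1$. By (F2), for each $\gamma\in F$ and $\tau\in T$ there is $a_{\gamma,\tau}\in A$ such that
\begin{equation}\label{eq:step}
\sigma(\bar\gamma\tau)^{-1}\gamma y=a_{\gamma,\tau}\,\sigma(\tau)^{-1}y\qquad\text{for all }y\in Y.
\end{equation}
Let $K'$ be the finite group generated by these elements. Put
\[
W:=\{(q,u\tau):(q,u)\in J,\ \tau\in\bar FT\}\supseteq J.
\]
Let $D\subseteq N$ be the finite set consisting of $\sigma(u)$ and $\sigma(q)\sigma(u)$ for $(q,u)\in W$, and of $\sigma(u)\sigma(\tau)a$ for $(q,u)\in J$, $\tau\in\bar FT$, and $a\in K'$. By (F2), there is a finite $K\subseteq A$ such that $\alpha y\in K\beta y$ whenever $y\in Y$ and $\alpha,\beta\in D$ satisfy $\bar\alpha=\bar\beta$.

The set $Z:=\{z\in X:\Stab(z)\leq AH\}$ is $N$-invariant and contains $Y$. For $q\neq1$ and $z\in Z$, we have $\sigma(q)z\notin Az$. Let $c_q$ be the coloring of $Z$ given by Lemma~\ref{lem:color} for $\sigma(q)$ and $K$. Then
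\begin{equation}\label{eq:image}
c_q(\alpha y)=c_q(\beta y)\qquad\text{if }y\in Y,\ \alpha,\beta\in D,\text{ and }\bar\alpha=\bar\beta.
\end{equation}
For $y\in Y$ and $(q,u)\in W$, define $w_y(q,u):=c_q(\sigma(u)y)$. If $(q,u)$ and $(q,qu)$ are both in $W$, then \eqref{eq:image} gives
\[
w_y(q,qu)=c_q(\sigma(q)\sigma(u)y)\neq w_y(q,u).
\]
So $w_y$ extends to an element of $\Omega$. Put $y$ in $U_i$ if its extensions lie in $V_i$. This defines a partition of $Y$ into relatively clopen sets. Let $S:=\sigma(T)K'$.

\subsection*{Verification}
Let $y_0,\dots,y_m\in U_i$, with $y_{j+1}=\delta_jy_j$ and $\delta_j\in F$. Put $\tau_0:=1$ and $\tau_{j+1}:=\bar\delta_j\tau_j$. Fix $w\in\Omega$ extending $w_{y_0}$. We show by induction on $j$ that
\[
y_j\in\sigma(\tau_j)K'y_0,\qquad\tau_jw\in V_i,\qquad\tau_j\in T.
\]
This is clear for $j=0$. Assume it up to $j$. Applying \eqref{eq:step} to $y_j$, we get $y_{j+1}=\sigma(\tau_{j+1})ay_0$ for some $a\in K'$. Since $\tau_{j+1}\in\bar FT$, it follows from \eqref{eq:image} that, for $(q,u)\in J$,
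\[
w_{y_{j+1}}(q,u)=c_q(\sigma(u)\sigma(\tau_{j+1})ay_0)=c_q(\sigma(u\tau_{j+1})y_0)=(\tau_{j+1}w)(q,u).
\]
As $y_{j+1}\in U_i$, we have $\tau_{j+1}w\in V_i$. Then $\tau_{j+1}\in T$, by the choice of $T$. This completes the induction, and $y_m\in Sy_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lamp}]
By Theorem~\ref{thm:sum}, it suffices to cover each $Y=Y_H$ by finitely many learnable $G_\delta$ sets. Let $d$ be as in Lemma~\ref{lem:cover}. We define finite symmetric sets $B_n$ and tame relations $P_{n,0},\dots,P_{n,d}$ on $Y$, starting from $B_0:=\{1\}$.

Given $B_{n-1}$, put $C:=B_{n-1}B_{n-1}\cap N$. Apply Lemma~\ref{lem:cover} to $F:=CC$, obtaining $U_{n,0},\dots,U_{n,d}$ and $S$. Divide each $U_{n,i}$ into its components under steps from $F$. If $O\neq O'$ are components of $U_{n,i}$, then $CO\cap CO'=\emptyset$. Let $P_{n,i}$ be the equivalence relation on $Y$ whose classes are the sets $CO\cap Y$, the remaining points being singletons. It is bounded by $CSC$. It is tame, since two points of a component are joined by a path of fewer than $|S|$ steps. Let $B_n$ be a finite symmetric set containing $B_{n-1}$, $CSC$, and $\gamma_n$.

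By (F1), every $y\in U_{n,i}$ satisfies
\[
B_{n-1}B_{n-1}y\cap Y=Cy\cap Y\subseteq[y]_{P_{n,i}}.
\]
By Lemma~\ref{lem:nest}, the set of points that lie in $U_{n,i}$ for infinitely many $n$ is learnable, for each $i\leq d$. These $d+1$ sets are $G_\delta$, and they cover $Y$. So $X$ is learnable. The remaining assertions follow from Theorem~\ref{thm:char} and Lemma~\ref{lem:universal}.
\end{proof}

\section{When the stabilizer is never settled}

The method of Section~5 does not apply to $\bigoplus_\omega\Z$. There a stabilizer may have infinite rank, and its free part is not determined by finitely many elements. We will count mind changes instead.

\begin{thm}\label{thm:poly}
If $\Gamma$ has local polynomial growth, then every $\Gamma$-space is learnable. Consequently, every continuous action of $\Gamma$ on a zero-dimensional separable metrizable space embeds continuously into $E_0$.
\end{thm}

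The proof is a finite injury construction with one strategy for each scale. A strategy cuts the orbits along spheres around markers. It receives \emph{requests} to keep certain points away from the cuts, reacts by enlarging nearby spheres, and passes the requests that it cannot meet to the next smaller scale. The number of requests passed on near a point will not depend on the number received.

Moving new cuts away from old ones goes back to the orthogonal markers of \cite{GJ15}. Carving balls with adjustable radii is used in \cite{BY25,GMRS26}, and our balancing of consecutive scales resembles that of \cite[Theorem~7.3]{CJM23} and \cite[Theorem~C]{GMRS26}. The additional task here is to work without knowing which group elements fix the input.

\subsection{One strategy}
Fix a $\Gamma$-space $X$. For a finite set $B\subseteq\Gamma$, a sequence $(I^t)$ of subsets of $X$ is \emph{$(B,b)$-sparse} if, for every $x$, the set $Bx$ meets $I^t$ for at most $b$ values of $t$.

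\begin{lemma}\label{lem:strategy}
Let $F\ni1$ be a finite symmetric subset of $\Gamma$. Let $r,s,b,\mu,L$ be positive integers, with $r$ even, such that
\[
5sb\leq r,\qquad|F^{4r}|\leq\mu|F^{r/2}|,\qquad|F^{10rL}|<2^L.
\]
There is a procedure that turns any sequence $(I^t)_{t\in\omega}$ of clopen sets into a sequence $(G^t)_{t\in\omega}$ of clopen sets, with $G^t$ depending only on $I^0,\dots,I^t$, such that the following hold whenever $(I^t)$ is $(F^{3r},b)$-sparse.
\begin{itemize}
\item[(a)] The sets $O^t:=(I^t\cup G^{t-1})\smallsetminus G^t$, where $G^{-1}:=\emptyset$, form an $(F^s,5L(\mu+1))$-sparse sequence.
\item[(b)] There is a tame relation $P$ on $X$, bounded by $F^{3r}$, such that $F^sx\subseteq[x]_P$ whenever $x\in G^t$ for all large $t$.
\end{itemize}
\end{lemma}

Informally, $I^t$ is the set of points requesting protection at stage $t$, $G^t$ is the set of protected points, and $O^t$ is the set of requests passed on.

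\begin{proof}
Let $d(x,y)$ be the least $j$ with $y\in F^jx$, or $\infty$ if there is none.

\subsection*{Construction}
At stage $t$, assign to each $v\in X$ the radius
\[
\rho^t(v):=r+5s\cdot|\{t'\leq t:F^{3r}v\cap I^{t'}\neq\emptyset\}|.
\]
This is a continuous function of $v$. Choose a partition of $X$ into finitely many clopen \emph{cells} of diameter at most $2^{-t}$, on each of which $\rho^t$ is constant. Write $y\sim_tz$ if $y$ and $z$ are in the same cell. For $t\geq1$ we also require, by uniform continuity, that
\begin{equation}\label{eq:fine}
y\sim_tz\ \Rightarrow\ \gamma y\sim_{t-1}\gamma z\qquad\text{for all }\gamma\in F^{10rL}.
\end{equation}
In particular, each partition refines the previous one.

Next we update a clopen set of \emph{markers}, starting from $S^{-1}:=\emptyset$. First, dismiss every $v\in S^{t-1}$ for which there is $v'\in S^{t-1}$ with $d(v,v')\leq r$ and $v\not\sim_tv'$. Then go through the cells in some order, each time adding all points of the cell that are at distance more than $r$ from the current markers. The result $S^t$ is clopen, and:
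\begin{itemize}
\item[(M1)] every point is within distance $r$ of $S^t$;
\item[(M2)] if $v,v'\in S^t$ and $d(v,v')\leq r$, then $v\sim_tv'$.
\end{itemize}
For $v\in S^t$, put $d^t(y,v):=\min\{d(y,v'):v'\in S^t,\ v'\sim_tv\}$. This function is $1$-Lipschitz in $y$ with respect to $d$. Finally, let
\[
G^t:=\{y:|d^t(y,v)-\rho^t(v)|>s\text{ for all }v\in S^t\}.
\]
The condition depends only on the cell of $v$, so $G^t$ is clopen.

\subsection*{Verification}
Assume that $(I^t)$ is $(F^{3r},b)$-sparse. Then $r\leq\rho^t(v)\leq2r$ for all $t$ and $v$. Fix $x\in X$. Call a stage $t$ \emph{calm} for $x$ if $t\geq2$ and the relations $\sim_{t-1}$ and $\sim_t$ coincide on $F^{5r}x$.

\begin{claim}\label{claim:mind}
At most $5L$ stages are not calm.
\end{claim}

\begin{proof}
Otherwise, there are stages $2\leq t_1<\dots<t_L$, none of them calm, with $t_{i+1}\geq t_i+5$. For each $i$, choose $\gamma,\delta\in F^{5r}$ such that $\gamma x$ and $\delta x$ are related by $\sim_{t_i-1}$ but not by $\sim_{t_i}$. Put $h_i:=\gamma^{-1}\delta\in F^{10r}$. By \eqref{eq:fine},
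\[
h_ix\sim_{t_i-2}x\qquad\text{and}\qquad h_ix\not\sim_{t_i+1}x.
\]
The $2^L$ products $h_1^{\varepsilon_1}\cdots h_L^{\varepsilon_L}$, with $\varepsilon_j\in\{0,1\}$, lie in $F^{10rL}$. So two of them coincide. Cancelling on the left, we get $h_iu=u'$ for some $i$, where $u$ and $u'$ are products of distinct elements $h_j$ with $j>i$.

For such $j$ we have $h_jx\sim_{t_i+3}x$, and hence $\gamma h_jx\sim_{t_i+2}\gamma x$ for all $\gamma\in F^{10rL}$. Removing the factors one at a time from the right gives $ux\sim_{t_i+2}x$ and $u'x\sim_{t_i+2}x$. Therefore
\[
h_ix\sim_{t_i+1}h_iux=u'x\sim_{t_i+1}x,
\]
a contradiction.
\end{proof}

\begin{claim}\label{claim:markers}
If $t$ is calm, then $S^t\cap F^{3r}x=S^{t-1}\cap F^{3r}x$.
\end{claim}

\begin{proof}
By (M2) at stage $t-1$, no marker in $F^{4r}x$ is dismissed at stage $t$. By (M1) at stage $t-1$, no point of $F^{3r}x$ is then added.
\end{proof}

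\begin{claim}\label{claim:count}
In any interval $J$ of calm stages, $O^t$ meets $F^sx$ for at most $\mu$ values of $t$.
\end{claim}

\begin{proof}
The set $S^t\cap F^{3r}x$ and its partition by $\sim_t$ are the same throughout $J$ and at the stage preceding $J$. From each class of this partition choose a point nearest to $x$, obtaining $v_1,\dots,v_m$. Write $v_i=\delta_ix$ with $\delta_i\in F^{3r}$. By (M2), the sets $F^{r/2}\delta_i$ are pairwise disjoint. They are contained in $F^{4r}$, so $m\leq\mu$.

Let $t\in J$ and $y\in O^t\cap F^sx$. Since $y\notin G^t$, some $v\in S^t$ satisfies $|d^t(y,v)-\rho^t(v)|\leq s$. Then $d^t(x,v)\leq2r+2s\leq3r$. So we may take $v=v_i$ for some $i$, and
\begin{equation}\label{eq:hit}
|d(x,v_i)-\rho^t(v_i)|\leq2s.
\end{equation}

We show that $\rho^t(v_i)>\rho^{t-1}(v_i)$. If $y\in I^t$, this holds because $d(y,v_i)\leq2r+3s\leq3r$. Otherwise $y\in G^{t-1}$. We have $d^t(y,v_i)\leq2r+s$, and all points within distance $2r+s$ of $y$ lie in $F^{3r}x$. Hence $d^{t-1}(y,v_i)=d^t(y,v_i)$. As $y\in G^{t-1}\smallsetminus G^t$, the radius of $v_i$ must have changed.

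Radii only increase, and they do so in steps of $5s$. So, for each $i$, there is at most one stage at which the radius of $v_i$ moves to a value satisfying \eqref{eq:hit}.
\end{proof}

By Claim~\ref{claim:mind}, the calm stages form at most $5L$ maximal intervals. Together with Claim~\ref{claim:count}, this proves (a).

For (b), Claims~\ref{claim:mind} and~\ref{claim:markers} show that the sets $S^t$ converge pointwise to a guessable set $S$, which still satisfies (M1). The radii converge to a function $\rho\leq2r$ with guessable fibers. Define
\[
y\mathrel{P}z\ \Leftrightarrow\ (\forall v\in S)\,\big(d(y,v)\leq\rho(v)\leftrightarrow d(z,v)\leq\rho(v)\big).
\]
By (M1), $P$ is bounded by $F^{3r}$. Only markers within distance $2r$ of $y$ or $z$ matter, so $P$ is tame.

Suppose that $x\in G^t$ for all large $t$, and let $v\in S\cap F^{3r}x$. For large $t$, we have $v\in S^t$ and $\rho^t(v)=\rho(v)$, and the cells separate the points of $F^{3r}x$. Then $d^t(x,v)=d(x,v)$, so $|d(x,v)-\rho(v)|>s$. The last inequality is trivial for $v\in S\smallsetminus F^{3r}x$. Hence $F^sx\subseteq[x]_P$.
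\end{proof}

\subsection{Putting the strategies together}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Put
\[
r_n:=2^{n^2},\quad s_n:=6r_{n-1},\quad\mu_n:=n,\quad L_n:=n^3,\quad b_n:=5L_{n+1}(\mu_{n+1}+1)+1.
\]
Since $r_n/r_{n-1}=2^{2n-1}$ and $b_n$ is a polynomial in $n$, there is $n_0\geq2$ such that $5s_nb_n\leq r_n$ for all $n\geq n_0$. Consider the inequalities
\[
|F^{4r_n}|\leq\mu_n|F^{r_n/2}|,\qquad|F^{10r_nL_n}|<2^{L_n}.
\]
For $F=\{1\}$, they hold for all $n\geq1$. For any fixed finite symmetric $F\ni1$, they hold for all large $n$, by \eqref{eq:growth}. So there are finite symmetric sets $1\in F_1\subseteq F_2\subseteq\cdots$, with union $\Gamma$, such that $F_n$ satisfies the $n$th pair of inequalities.

\subsection*{Construction}
For $n\geq n_0$, \emph{strategy $n$} runs the procedure of Lemma~\ref{lem:strategy} with parameters $F_n,r_n,s_n,b_n,\mu_n,L_n$, starting its clock at stage $n$. Denote its sets by $I^t_n$, $G^t_n$, $O^t_n$, for $t\geq n$. Its inputs are
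\[
I^n_n:=X\qquad\text{and}\qquad I^t_n:=O^t_{n+1}\quad\text{for }t>n.
\]
At stage $t$ the strategies act in the order $t,t-1,\dots,n_0$, so all these sets are well defined and clopen.

\subsection*{Verification}
Fix a stage $T$. We show by downward induction on $n\leq T$ that $(I^t_n)_{n\leq t\leq T}$ is $(F_n^{3r_n},b_n)$-sparse. This is trivial for $n=T$. Assume it for $n+1$. Extend the inputs of strategy $n+1$ by empty sets after stage $T$, which does not affect its earlier outputs. By Lemma~\ref{lem:strategy}(a), the sequence $(O^t_{n+1})_{n<t\leq T}$ is $(F_{n+1}^{s_{n+1}},b_n-1)$-sparse. Since $F_n^{3r_n}\subseteq F_{n+1}^{s_{n+1}}$, and there is just one more input $I^n_n$, the induction goes through.

As $T$ was arbitrary, Lemma~\ref{lem:strategy} applies to the full run of every strategy. Let $P_n$ be the relation that it gives for strategy $n$. Say that strategy $n$ \emph{protects} $x$ if $x\in G^t_n$ for all large $t$.

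We claim that every $x$ is protected by infinitely many strategies. Suppose that no strategy $m\geq n$ protects $x$. If $m\geq n$ and $x\in I^t_m$, let $t'\geq t$ be least with $x\notin G^{t'}_m$; then $x\in O^{t'}_m$. If moreover $m>n$, this means that $x\in I^{t'}_{m-1}$. Starting from $x\in I^m_m$ and descending to strategy $n$, we find a stage $t\geq m$ with $x\in O^t_n$. Since $m$ was arbitrary, $x\in O^t_n$ for infinitely many $t$. This contradicts Lemma~\ref{lem:strategy}(a).

Put $B_n:=F_n^{3r_n}$. These sets increase to $\Gamma$, and $P_n$ is bounded by $B_n$. If strategy $n$ protects $x$, then
\[
B_{n-1}B_{n-1}x\subseteq F_n^{s_n}x\subseteq[x]_{P_n}.
\]
By Lemma~\ref{lem:nest}, $X$ is learnable. The second assertion follows from Theorem~\ref{thm:char} and Lemma~\ref{lem:universal}.
\end{proof}

\section{Conclusions}

We have read a continuous embedding into $E_0$ as a learner that chooses representatives of orbits, and we have handled stabilizers in two ways. When they fall into countably many types modulo a slow subgroup, the types can be learned separately. When the group has local polynomial growth, the number of mind changes at each scale is small enough for the smaller scales to absorb. Weiss's question in full is not settled by these methods. We end with three problems that they suggest.

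\begin{enumerate}
\item Does Theorem~\ref{thm:lamp} hold for every locally finite normal subgroup $A$? Slowness was used only in Lemma~\ref{lem:color}.
\item Theorem~\ref{thm:poly} deals with increasing unions of virtually nilpotent groups, while Theorem~\ref{thm:lamp} deals with a single polycyclic group. Is every $\Gamma$-space learnable when $\Gamma$ is locally polycyclic?
\item Is every $\Gamma$-space with a hyperfinite orbit relation learnable? A positive answer would make the Borel and continuous forms of Weiss's question equivalent.
\end{enumerate}

\end{document}
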